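\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pt}[1]{\medskip\noindent{\bf #1.}\ }

\begin{document}

\title[Beyond Kesten's bound]
{Beyond Kesten's bound\\ for the number of self-avoiding walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\bigskip
\begin{quote}
{\small
{\bf Abstract:}
We describe a way to turn an arbitrary self-avoiding walk on $\Z^d$ into a
bridge at a small cost in entropy. The walk is prolonged by auxiliary paths
living on a geometric sequence of scales. Each auxiliary path is obtained by
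cutting a shorter walk into pieces of a suitable length and unfolding it. Each
also randomises the position of the next one, so that few intersections with
the original walk are created. These intersections are then removed at a
polynomial cost apiece.

As a result, the number $c_n$ of $n$-step self-avoiding walks satisfies
$c_n\le\mu^n\exp(Cn^{1/d}\log^2n)$ for $d\ge3$, where $\mu$ is the connective
constant. This lowers the exponent $2/(d+2)$ obtained by Kesten in 1964: from
$2/5$ to $1/3$ in three dimensions, and from $1/3$ to $1/4$ in four. We prove
lower bounds of the same form for the numbers of bridges and polygons, and
deduce rates for the approximation of $\mu$ by walks with finite memory and by
walks in a tube.
}
\end{quote}

\bigskip\noindent
{\it 2020 Mathematics Subject Classification.} 82B41, 60K35, 05A16, 82D60.

\medskip\noindent
{\it Keywords and phrases.} Self-avoiding walk, connective constant, bridges,
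polygons, Hammersley--Welsh bound, Kesten's bound.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Self-avoiding polymers}\label{sec-intro}

The self-avoiding walk is the basic lattice model of a linear polymer whose
monomers cannot overlap. The number of configurations grows exponentially with
the length of the chain. The correction to this growth measures how much the
chain gains from having free ends. It is believed to be at most a power of the
length, but in the physical dimension three only stretched exponential bounds
are available. The subject of this paper is the exponent in these bounds.

Section~\ref{sec-model} defines the objects to be counted, and
Section~\ref{sec-known} recalls what is known about them.
Section~\ref{sec-results} states our results and outlines the method.
Section~\ref{sec-comp} formulates a stronger comparison between walks and
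bridges, together with three lemmas. The proofs occupy
Sections~\ref{sec-proof}--\ref{sec-rest}, and Section~\ref{sec-disc} discusses
the limits of the method. The standard reference for the model is \cite{MS}.

\subsection{Walks, bridges and polygons}\label{sec-model}

Fix $d\ge2$. For $x\in\Z^d$ write $x=(x^1,x^\perp)$ with $x^1\in\Z$ and
$x^\perp\in\Z^{d-1}$. We call $x^1$ the {\em height} of $x$, and we denote the
unit vectors by $e_1,\dots,e_d$. A {\em path} of length $|\omega|=n\ge0$ is a
nearest-neighbour sequence $\omega=(\omega_0,\dots,\omega_n)$ with
$\omega_0=0$. Its {\em height} is $\omega_n^1$ and its {\em offset} is
$\omega_n^\perp$. A {\em walk} is a path whose points are distinct. A
{\em half-space walk} is a walk with $\omega_t^1>0$ for $1\le t\le n$. A
{\em bridge} is a walk with
\begin{equation}\label{bridge}
0<\omega_t^1\le\omega_n^1,\qquad 1\le t\le n.
\end{equation}
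The path of length zero counts as a half-space walk and as a bridge.

Let $c_n$ and $b_n$ be the numbers of walks and of bridges of length $n$. For
even $n\ge4$, let $p_n$ be the number of self-avoiding polygons with $n$ edges,
counted up to translation. A part of a walk is a walk, and a concatenation of
bridges is a bridge. Hence $c_{n+m}\le c_nc_m$ and $b_{n+m}\ge b_nb_m$. It
follows that the {\em connective constant}
$\mu=\lim_{n\to\infty}c_n^{1/n}\in[1,2d]$ exists and that
\begin{equation}\label{basic}
b_n\le\mu^n\le c_n,\qquad n\ge0
\end{equation}
(see \cite[Section 1.2]{MS}).

\subsection{Known bounds}\label{sec-known}

The classical upper bounds on $c_n$ are the following.

\begin{theorem}[Hammersley--Welsh and Kesten bounds]\label{thm-old}
Fix $d\ge2$. There is a $C<\infty$ such that, for all $n\ge2$:
\begin{enumerate}
\item[(i)] $c_n\le\mu^n\exp(Cn^{1/2})$.
\item[(ii)] $c_n\le\mu^n\exp(Cn^{2/(d+2)}\log n)$.
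\end{enumerate}
\end{theorem}

\noindent
Part (i) is due to Hammersley and Welsh \cite{HW}. Part (ii) is due to Kesten
\cite{Ke}; see also \cite[Section 3.3]{MS}.

For $d\ge5$, Hara and Slade \cite{HS} showed with the lace expansion that
$c_n/\mu^n$ converges. For $d=3$ one expects $c_n/\mu^n$ to grow like
$n^{\gamma-1}$ with $\gamma\approx1.157$ \cite{Cl}. For $d=4$ one expects it to
grow like $(\log n)^{1/4}$. The corresponding statement is proved in \cite{BBS}
for the susceptibility of a continuous-time weakly self-avoiding walk at small
coupling.

Later work on the counting problem in low dimensions has concentrated on
part (i). Hutchcroft \cite{Hu} replaced $Cn^{1/2}$ by $o(n^{1/2})$, using the
sub-ballisticity theorem of Duminil-Copin and Hammond \cite{DH}. That theorem
has recently been made quantitative in \cite{APPP}. Duminil-Copin, Ganguly,
Hammond and Manolescu \cite{DGHM} obtained an exponent below $\frac12$ on the
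hexagonal lattice, and along a subsequence on $\Z^2$. See \cite{Sq} for recent
work on the square lattice. To our knowledge, the exponent in
Theorem~\ref{thm-old}(ii) has remained the best one for $d=3$ and $d=4$.

Lower bounds for bridges carry over to polygons.

\begin{theorem}[Polygons from bridges]\label{thm-poly}
Fix $d\ge2$. There is a $\kappa>0$ such that
$p_{2m+2}\ge\kappa\,m^{-d-3}\,b_m^2$ for all $m\ge1$.
\end{theorem}

\noindent
This is \cite[Theorem 3.2.4]{MS}, rewritten for unrooted polygons. Apart from
\eqref{basic}, it is the only result from the literature that our proofs use,
and it enters only in Corollary~\ref{cor-poly}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}\label{sec-results}

Section~\ref{sec-main} contains the bounds for walks, bridges and polygons, and
Section~\ref{sec-approx} their consequences for the connective constant.
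Section~\ref{sec-method} explains the method and where its ingredients come
from. From now on $d\ge3$, and $C$ denotes a finite positive constant that
depends only on $d$ and may change from line to line.

\subsection{The correction to exponential growth}\label{sec-main}

\begin{theorem}[Walks and bridges]\label{thm-main}
For all $n\ge2$:
\begin{enumerate}
\item[(i)] $c_n\le\mu^n\exp\bigl(Cn^{1/d}\log^2n\bigr)$.
\item[(ii)] $b_n\ge\mu^n\exp\bigl(-Cn^{1/d}\log^2n\bigr)$.
\end{enumerate}
\end{theorem}

\noindent
Theorem~\ref{thm-main} is proved in Sections~\ref{sec-proof}--\ref{sec-lemmas}.
Since $\frac1d<\frac2{d+2}$ for $d\ge3$, part (i) improves on Kesten's bound by
a power of $n$ in the exponent. On $\Z^3$ the exponent drops from $\frac25$ to
$\frac13$, and on $\Z^4$ from $\frac13$ to $\frac14$. For $d\ge5$ part (i) is
weaker than \cite{HS}.

\begin{cor}[Polygons]\label{cor-poly}
For all even $n\ge4$,
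\begin{equation}
p_n\ge\mu^n\exp\bigl(-Cn^{1/d}\log^2n\bigr).
\end{equation}
\end{cor}

\noindent
Corollary~\ref{cor-poly} is proved in Section~\ref{sec-rest}.

\subsection{Approximation of the connective constant}\label{sec-approx}

For $T\in\N$, let $\mu_T^{\rm mem}$ be the exponential growth rate of the
number of paths in which any $T+1$ consecutive points are distinct. Let
$\mu_T^{\rm tube}$ be the exponential growth rate of the number of walks that
stay in $\Z\times\{-T,\dots,T\}^{d-1}$. Both rates are defined as the limit
superior of an $n$-th root. Clearly
$\mu_T^{\rm tube}\le\mu\le\mu_T^{\rm mem}$.

\begin{cor}[Finite memory and tubes]\label{cor-approx}
For all $T\ge2$,
\begin{equation}
\mu_T^{\rm mem}-\mu_T^{\rm tube}\le C\,T^{-1+1/d}\log^2T.
\end{equation}
\end{cor}

\noindent
Corollary~\ref{cor-approx} is also proved in Section~\ref{sec-rest}. For $d=3$
it gives the rate $T^{-2/3}\log^2T$. For $\mu_T^{\rm mem}-\mu$,
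Theorem~\ref{thm-old}(ii) gives only $T^{-3/5}\log T$.

\subsection{The method and its sources}\label{sec-method}

Our approach loosely resembles the method that van der Hofstad, den Hollander and
K\"onig \cite{HHK} devised for weak interaction limits of one-dimensional
polymers. They cut the path into pieces whose length is tuned to the problem.
For upper bounds they discard the interaction between the pieces. For lower
bounds they make the pieces resemble bridges and pay a controlled price for the
overlap that remains. An invariance principle describes a single piece.

Our setting differs in two respects. No invariance principle is
available, so we use only that a piece of length $\rho^d$ must travel a
distance $\rho$. Also, overlaps are forbidden rather than penalised, so we show
that each of them can be removed at a polynomial price. The argument then runs
as follows. To turn a walk of length $N$ into a bridge, we must lead its
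endpoint out of the region that the walk occupies. Let $K\approx N^{1/d}$.
\begin{enumerate}
\item[(a)] Cutting a walk of length of order $K\rho^d$ into pieces of length
$\rho^d$ and unfolding it produces bridges, which we call {\em spacers}. Their
endpoint can be chosen among $(K\rho)^d$ sites, at a cost of order $K\log N$ in
entropy.
\item[(b)] Attach a spacer of scale $\rho$ with a random endpoint, and then a
spacer of scale $2\rho$. The expected number of points that the second spacer
shares with the original walk is of order at most
$K\rho^d\cdot N/(K\rho)^d\approx K$, whatever the value of $\rho$.
\item[(c)] After $O(\log N)$ doublings of $\rho$, the endpoint is spread widely
enough for one unfolded part of the walk itself to complete the exit. We are
left with $O(K\log N)$ intersections, each costing $O(\log N)$.
\end{enumerate}

Several ingredients are classical. The decomposition of half-space walks into
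bridges is that of \cite{HW}. Unfolding the zigzags in the interior of a walk
is used in \cite{DH}. Kesten \cite{Ke} already joins two walks after a
translation, chosen by averaging so that there are few intersections, and then
disposes of these intersections. Our Lemma~\ref{lem-loop} and step (c) are in
the spirit of his proof. His translation is realised by a single deterministic
path, so its size is limited by the entropy that one is prepared to spend. The
new ingredients are the spacers, which reach much further for the same entropy,
and their use on all scales in succession.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comparison with bridges}\label{sec-comp}

We derive Theorem~\ref{thm-main} from a comparison between walks and bridges
{\em with the same offset}. Keeping track of the offset makes an induction
possible, because the comparison for short walks is what supplies spacers with
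prescribed endpoints. The comparison is stated in Section~\ref{sec-compstate}.
The tools for its proof are stated in
Sections~\ref{sec-spacers}--\ref{sec-soft} and proved in
Section~\ref{sec-lemmas}.

\subsection{The comparison inequality}\label{sec-compstate}

We identify a path with its sequence of steps and write $\omega\circ\omega'$
for concatenation. The {\em weight} of a finite set $\cA$ of paths is
\begin{equation}
W(\cA)=\sum_{\omega\in\cA}\mu^{-|\omega|}.
\end{equation}
For $y\in\Z^{d-1}$, let $\cC_n(y)$, $\cH_n(y)$ and $\cB_n(y)$ be the sets of
walks, half-space walks and bridges of length $n$ and offset $y$. For $n\ge1$,
let $f(n)$ be the smallest non-negative number such that
\begin{equation}\label{fdef}
W(\cC_n(y))\le e^{f(n)}\sum_{m=n}^{2n}W(\cB_m(y))
\qquad\text{for all }y\in\Z^{d-1}.
\end{equation}
This number is finite. Indeed, if $\cC_n(y)\neq\emptyset$ then $\|y\|_1\le n$,
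and $\cB_{n+1}(y)$ contains the path that makes one step $e_1$, follows a
shortest route to $(1,y)$, and ends with $n-\|y\|_1$ steps $e_1$.

Put $F(n)=\max_{1\le\ell\le n}f(\ell)$. Summing \eqref{fdef} over $y$ and using
\eqref{basic}, we get
\begin{equation}\label{cF}
c_\ell\,\mu^{-\ell}\le(\ell+1)\,e^{F(n)},\qquad 0\le\ell\le n.
\end{equation}

\begin{prop}[Comparison]\label{prop-comp}
There is an $A<\infty$ such that $f(n)\le An^{1/d}\log^2(n+1)$ for all $n\ge1$.
\end{prop}

\noindent
Proposition~\ref{prop-comp} is proved in Section~\ref{sec-proof}.

\subsection{Stretched walks and spacers}\label{sec-spacers}

In the next two lemmas, $K,\rho\in\N$ are arbitrary and $n=dK\rho^d$.

\begin{lemma}[Stretching]\label{lem-stretch}
The walks of length $n$ and height at least $K\rho$ have weight at least
$(2d)^{-1}n^{-2K-1}$.
\end{lemma}

\begin{lemma}[Spacers]\label{lem-spacer}
There is a set $E\subset\Z^d$ with $|E|=(K\rho)^d$ that has the following
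property. For each $x\in E$ there is a set $\Gamma(x)$ of bridges, ending at
$x$ and of length at most $4dn$, such that
\begin{equation}\label{spacerweight}
W(\Gamma(x))\ge\exp\bigl(-C[K\log n+F(2n)]\bigr).
\end{equation}
\end{lemma}

\subsection{Bridges with few intersections}\label{sec-soft}

A {\em soft bridge} is a path that satisfies \eqref{bridge} but need not be
self-avoiding. For a path $\omega$, let
\begin{equation}
R(\omega)=\#\bigl\{t\colon\omega_t\in\{\omega_0,\dots,\omega_{t-1}\}\bigr\}
\end{equation}
be the number of its {\em repeat times}. If $\omega$ and $\omega'$ are soft
bridges, then so is $\omega\circ\omega'$. All points of the second part, except
its starting point, lie strictly higher than all points of the first part, so
\begin{equation}\label{Radd}
R(\omega\circ\omega')=R(\omega)+R(\omega').
\end{equation}
Let $\cB_m^J(y)$ be the set of soft bridges of length $m$ and offset $y$ with
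$R\le J$. In particular, $\cB_m^0(y)=\cB_m(y)$.

\begin{lemma}[Loop removal]\label{lem-loop}
For all $m\ge0$, $J\ge1$ and $y\in\Z^{d-1}$,
\begin{equation}
|\cB_m^J(y)|\le(m+2J)^{4J}\,|\cB_{m+2J}(y)|.
\end{equation}
\end{lemma}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

The main work is an estimate for half-space walks, stated in
Section~\ref{sec-half}. We deduce Proposition~\ref{prop-comp} and
Theorem~\ref{thm-main} from it in Section~\ref{sec-deduce}, and prove it in
Section~\ref{sec-halfproof}.

\subsection{Half-space walks}\label{sec-half}

Put $M_N=\lfloor d\,2^{d+1}N^{1-1/d}\rfloor$.

\begin{prop}\label{prop-half}
There is an $N_0$, depending only on $d$, such that for all $N\ge N_0$,
$0\le\ell\le N+1$ and $y\in\Z^{d-1}$,
\begin{equation}\label{half}
W(\cH_\ell(y))\le e^{G(N)}\sum_{\ell\le m\le\ell+N/4}W(\cB_m(y)),
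\end{equation}
where
\begin{equation}\label{Gdef}
G(N)=CN^{1/d}\log^2N+CF(M_N)\log N.
\end{equation}
\end{prop}

\subsection{Proof of Proposition \ref{prop-comp} and Theorem \ref{thm-main}}
\label{sec-deduce}
\mbox{}

\pt{1} Let $N\ge\max\{N_0,2\}$ and $\omega\in\cC_N(y)$. Let $t$ be the last
time at which $\omega$ attains its minimal height. The steps after time $t$
form a half-space walk $\omega^+$ of length $N-t$. Now list the first $t$ steps
in reverse order and change the sign of their first coordinate. The result is
an isometric copy of the first part of $\omega$, run backwards, and its heights
are non-negative. Putting a step $e_1$ in front gives a half-space walk
$\omega^-$ of length $t+1$. The pair $(\omega^-,\omega^+)$ determines $\omega$,
and the two offsets add up to $y$. Hence
\begin{equation}\label{split}
W(\cC_N(y))\le\mu\sum_{t=0}^N\sum_{z\in\Z^{d-1}}
W(\cH_{t+1}(z))\,W(\cH_{N-t}(y-z)).
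\end{equation}
Apply \eqref{half} to both factors. By concatenation,
\begin{equation}
\sum_{z}W(\cB_{m_1}(z))\,W(\cB_{m_2}(y-z))\le W(\cB_{m_1+m_2}(y)).
\end{equation}
The lengths that occur satisfy $N+1\le m_1+m_2\le\frac32N+1\le2N$. Each value
of $m_1+m_2$ arises from at most $(N+1)^2$ triples $(t,m_1,m_2)$. Thus
$f(N)\le2G(N)+\log[\mu(N+1)^2]$, and so
\begin{equation}\label{rec}
f(N)\le C_1N^{1/d}\log^2N+C_1F(M_N)\log N
\end{equation}
for some $C_1$ depending only on $d$.

\pt{2} Choose $N_1\ge\max\{N_0,2\}$ such that, for all $N\ge N_1$,
\begin{equation}
M_N<N\qquad\text{and}\qquad C_1M_N^{1/d}\log N\le\tfrac12N^{1/d}.
\end{equation}
This is possible because $M_N=O(N^{1-1/d})$. Next choose $A\ge2C_1$ so large
that $f(n)\le An^{1/d}\log^2(n+1)$ for all $n<N_1$. Let $N\ge N_1$ and suppose
that this bound holds for all $n<N$. Then $F(M_N)\le AM_N^{1/d}\log^2N$, and
\eqref{rec} gives
\begin{equation}
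f(N)\le\bigl(C_1+\tfrac12A\bigr)N^{1/d}\log^2N\le AN^{1/d}\log^2(N+1).
\end{equation}
By induction, Proposition~\ref{prop-comp} follows. Together with \eqref{cF}, it
yields Theorem~\ref{thm-main}(i).

\pt{3} For part (ii), put $g(n)=-\log(b_n\mu^{-n})$. This function is
subadditive, with $g(0)=0$ and $g(1)=\log\mu$. Let $n\ge2$ and
$N=\lfloor n/2\rfloor$. Summing \eqref{fdef} over $y$ and using $c_N\ge\mu^N$,
we find an $m\in[N,2N]$ with $g(m)\le f(N)+\log(N+1)$. Since
$0\le n-m\le\lceil n/2\rceil\le\frac23n$, we obtain
\begin{equation}
g(n)\le Cn^{1/d}\log^2(n+1)+\max_{0\le n'\le2n/3}g(n').
\end{equation}
Iterating this inequality gives
$g(n)\le\log\mu+C\sum_{j\ge0}(\frac23)^{j/d}\,n^{1/d}\log^2(n+1)$. This is
Theorem~\ref{thm-main}(ii). \qed

\subsection{Proof of Proposition \ref{prop-half}}\label{sec-halfproof}
\mbox{}

\pt{1} We first fix the scales. Let $K=\lceil N^{1/d}\rceil$. Because $d\ge3$,
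we have $N\ge K^2$ for large $N$. Let $L$ be the smallest non-negative integer
with $2^{Ld}\ge N/K^2$. Then
\begin{equation}\label{scales}
K^d\ge N,\qquad \frac N{K^2}\le2^{Ld}\le2^d\frac N{K^2},\qquad
L+1\le C\log N.
\end{equation}
For $0\le k\le L$, apply Lemma~\ref{lem-spacer} with $\rho=2^k$ and
$n=n_k=dK2^{kd}$. Call the resulting sets $E_k$ and $\Gamma_k(x)$, $x\in E_k$.
By \eqref{scales}, $2n_k\le M_N$, and $M_N\le N$ for large $N$. Therefore
\begin{equation}\label{Ddef}
|E_k|=K^d2^{kd},\qquad W(\Gamma_k(x))\ge e^{-D},\qquad
D=C[K\log N+F(M_N)].
\end{equation}

\pt{2} Next we cut the walk, as in \cite{HW}. The {\em span} of a half-space
walk is the maximal height of its points. Cut a half-space walk at the last
time at which this maximum is attained. The first part is a bridge whose height
equals the span. The second part, with the sign of its first coordinate
changed, is a half-space walk whose span is no larger. For the walk of length
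zero, both parts have length zero.

Fix $\omega\in\cH_\ell(y)$ and perform this operation $K$ times, each time on
the half-space walk left by the previous cut. We obtain bridges
$\beta_1,\dots,\beta_K$ and a half-space walk $\zeta$. They determine $\omega$,
their lengths add up to $\ell$, and their offsets add up to $y$. Let $i$ be the
first index for which $|\beta_i|$ is minimal. Then
\begin{equation}\label{betai}
|\beta_i|\le\frac{N+1}K,\qquad
\text{height of }\beta_i\ \ge\ \text{span of }\zeta.
\end{equation}
Write $\beta^*$ for the concatenation, in their original order, of the
$\beta_j$ with $j\neq i$.

\pt{3} We now choose random spacers, independently for $k=0,\dots,L$. Pick
$x_k$ uniformly from $E_k$. Given $x_k$, pick $\gamma_k$ and $\gamma_k'$
independently from $\Gamma_k(x_k)$, giving the element $\gamma$ probability
$\mu^{-|\gamma|}/W(\Gamma_k(x_k))$. Denote the law and expectation by
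$\mathbb P$ and $\mathbb E$. Put
$\boldsymbol\gamma=(\gamma_k,\gamma_k')_{k=0}^L$ and
$|\boldsymbol\gamma|=\sum_k(|\gamma_k|+|\gamma_k'|)$. Since $\gamma_k$
determines $x_k$, it follows from \eqref{Ddef} that every possible value of
$\boldsymbol\gamma$ satisfies
\begin{equation}\label{pointprob}
\mathbb P(\{\boldsymbol\gamma\})\le e^{2(L+1)D}\mu^{-|\boldsymbol\gamma|},
\qquad
|\boldsymbol\gamma|\le8d\sum_{k=0}^Ln_k\le CN^{1-1/d}.
\end{equation}

Let $\bar\gamma_k$ be $\gamma_k'$ with the signs of its last $d-1$ coordinates
changed. It is a bridge whose offset is opposite to that of $\gamma_k$. Define
\begin{equation}\label{pidef}
\eta=\gamma_0\circ\dots\circ\gamma_L\circ\beta_i,\qquad
\pi=\pi(\omega,\boldsymbol\gamma)
=\beta^*\circ(\zeta\circ\eta)\circ\bar\gamma_0\circ\dots\circ\bar\gamma_L.
\end{equation}
The path $\eta$ is a bridge. The path $\zeta\circ\eta$ has positive height at
all positive times. By \eqref{betai}, its final height is at least the span of
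$\zeta$. Hence $\zeta\circ\eta$ is a soft bridge. It follows that $\pi$ is a
soft bridge of length $\ell+|\boldsymbol\gamma|$ and offset $y$. By
\eqref{Radd}, and because $\zeta$ and $\eta$ are both self-avoiding,
\begin{equation}\label{Rpi}
R(\pi)=R(\zeta\circ\eta)
=\#\bigl\{1\le t\le|\eta|\colon\zeta_{|\zeta|}+\eta_t\in V\bigr\},
\end{equation}
where $V$ is the set of points of $\zeta$. Note that $|V|\le N+2\le3N$.

\pt{4} We estimate the expectation of \eqref{Rpi}, treating the parts of $\eta$
one at a time. The part $\gamma_0$ contributes at most its length, which is at
most $4dn_0=4d^2K$.

Let $1\le k\le L$, and condition on the variables of all levels other than
$k-1$. The $t$-th point of the part $\gamma_k$ is located at
$\zeta_{|\zeta|}+x_0+\dots+x_{k-1}+(\gamma_k)_t$. In this sum only $x_{k-1}$ is
still random, and it is uniform on $E_{k-1}$. So the point lies in $V$ with
probability at most $|V|/|E_{k-1}|$. By \eqref{scales}, the expected
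contribution of $\gamma_k$ is at most
\begin{equation}\label{levelk}
4dn_k\,\frac{3N}{|E_{k-1}|}
=12d^2\,2^d\,K\,\frac N{K^d}\le12d^2\,2^dK.
\end{equation}
For $\beta_i$ we average over $x_L$ in the same way. By \eqref{scales} and
\eqref{betai}, its expected contribution is at most
\begin{equation}
\frac{2N}K\cdot\frac{3N}{K^d2^{Ld}}\le\frac{6N}{K^{d-1}}\le6K.
\end{equation}
Altogether $\mathbb E[R(\pi)]\le CK\log N$, uniformly in $\omega$. By Markov's
inequality there is an integer $J$, not depending on $\omega$, $\ell$ or $y$,
such that
\begin{equation}\label{Jdef}
1\le J\le CK\log N,\qquad \mathbb P(R(\pi)\le J)\ge\tfrac12.
\end{equation}
Combining this with \eqref{pointprob}, we get for every
$\omega\in\cH_\ell(y)$
\begin{equation}\label{perwalk}
\mu^{-\ell}\le2e^{2(L+1)D}
\sum_{\boldsymbol\gamma\colon R(\pi(\omega,\boldsymbol\gamma))\le J}
\mu^{-|\pi(\omega,\boldsymbol\gamma)|}.
\end{equation}

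\pt{5} It remains to sum over $\omega$. By \eqref{pointprob} and \eqref{Jdef},
we may take $N_0$ so large that $|\boldsymbol\gamma|+2J\le N/4$ for all
possible $\boldsymbol\gamma$. In particular, $|\pi|+2J\le2N$.

The path $\pi$ consists of $K+2L+3$ parts: the $K$ bridges $\beta_j$, the walk
$\zeta$, and $2(L+1)$ spacers. The pair $(\omega,\boldsymbol\gamma)$ can be
recovered from $\pi$, the lengths of these parts and the index $i$. Hence each
$\pi$ comes from at most $K(2N+1)^{K+2L+3}\le e^{CK\log N}$ pairs. Summing
\eqref{perwalk} over $\omega$ therefore gives
\begin{equation}
W(\cH_\ell(y))\le2e^{2(L+1)D+CK\log N}
\sum_{\ell\le m\le\ell+N/4-2J}W(\cB_m^J(y)).
\end{equation}
For these values of $m$, Lemma~\ref{lem-loop} yields
\begin{equation}
W(\cB_m^J(y))\le(2N)^{4J}\mu^{2J}\,W(\cB_{m+2J}(y)).
\end{equation}
By \eqref{scales}, \eqref{Ddef} and \eqref{Jdef}, the logarithm of the total
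prefactor is at most $CK\log^2N+CF(M_N)\log N$. This proves
\eqref{half}--\eqref{Gdef}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Lemmas \ref{lem-stretch}--\ref{lem-loop}}\label{sec-lemmas}

\subsection{Proof of Lemma \ref{lem-stretch}}
\mbox{}

\pt{1} Cut a walk $\omega$ of length $n=dK\rho^d$ into $dK$ pieces of length
$\rho^d$. Each piece visits $\rho^d+1$ sites. On each piece, therefore, the
maximum and the minimum of some coordinate differ by at least $\rho$. Some
coordinate has this property on at least $K$ pieces. Exchange that coordinate
with the first one, and write $u(t)$ for the height of the resulting walk at
time $t$.

\pt{2} Among all sequences $0\le t_0<\dots<t_k\le n$ with $k\le2K$, take one
that maximises
\begin{equation}
\Sigma=\sum_{j=1}^k|u(t_j)-u(t_{j-1})|,
\end{equation}
and among the maximisers take one with $k$ minimal. One admissible sequence
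consists of a time of maximum and a time of minimum from each of the $K$ pieces
found above. Hence $\Sigma\ge K\rho$, and in particular $k\ge1$.

By the minimality of $k$, the increments $u(t_j)-u(t_{j-1})$ are non-zero and
alternate in sign. So the times $t_j$ are alternately {\em peaks} and
{\em valleys} of the sequence $u(t_0),\dots,u(t_k)$. Put $t_{-1}=0$ and
$t_{k+1}=n$. If $t_j$ is a peak, then it maximises $u$ on $[t_{j-1},t_{j+1}]$,
since otherwise moving $t_j$ would increase $\Sigma$. Likewise, a valley $t_j$
minimises $u$ on $[t_{j-1},t_{j+1}]$.

\pt{3} Change the sign of the first coordinate of all steps in those intervals
$[t_{j-1},t_j]$, $0\le j\le k$, that end in a valley. Do the same in
$[t_k,n]$ if $t_k$ is a peak. Let $v(t)$ be the height of the new path. On
$[t_{j-1},t_j]$, the function $v$ is maximal at the right endpoint if $j\le k$,
and minimal at the left endpoint if $j\ge1$.

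Let $s<t$. If none of $t_0,\dots,t_k$ lies in $[s,t]$, then
$|v(t)-v(s)|=|u(t)-u(s)|$. Otherwise, let $t_a,\dots,t_b$ be those that lie in
$[s,t]$. Then
\begin{equation}\label{unfold}
\begin{aligned}
v(t)-v(s)&=|u(t_a)-u(s)|+\sum_{j=a+1}^b|u(t_j)-u(t_{j-1})|+|u(t)-u(t_b)|\\
&\ge|u(t)-u(s)|.
\end{aligned}
\end{equation}
The other coordinates have not been touched. So no distance between two points
of the path has decreased, and the new path is a walk. Taking $s=0$ and $t=n$
in \eqref{unfold}, we see that its height is at least $\Sigma\ge K\rho$.

\pt{4} To recover $\omega$ from the new walk, it suffices to know the exchanged
coordinate and the sequence of $n$ signs applied to the steps. This sequence
changes value at most $2K+1$ times, so there are at most $2n^{2K+1}$
possibilities for it. The map is therefore at most $2dn^{2K+1}$-to-one. Since
$c_n\mu^{-n}\ge1$, the claim follows. \qed

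\subsection{Proof of Lemma \ref{lem-spacer}}

Call a set of paths {\em heavy} if its weight is at least
$\exp(-C[K\log n+F(2n)])$. The constant $C$ will be increased a number of times
that depends only on $d$. Until part 4, fix $h\in\{1,\dots,K\rho\}$.

\pt{1} Take a walk of length $n$ and height at least $K\rho$. Let $t$ be the
first time at which it has height $h$, and let $s$ be the last time before $t$
at which it has height $0$. The part between $s$ and $t$ is a bridge of height
$h$, and the other two parts are walks. Let $\cA(h)$ be the set of bridges of
height $h$ and length at most $n$. Ignoring the avoidance between the three
parts, we obtain from Lemma~\ref{lem-stretch} and \eqref{cF} that
\begin{equation}
(2d)^{-1}n^{-2K-1}\le\Bigl(\sum_{\ell=0}^nc_\ell\mu^{-\ell}\Bigr)^2W(\cA(h))
\le(n+1)^4e^{2F(n)}\,W(\cA(h)).
\end{equation}
Hence $\cA(h)$ is heavy.

\pt{2} The length and the offset take at most $n(2n+1)^{d-1}$ values on
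$\cA(h)$. So $\cA(h)$ has a heavy subset $\cA'$ on which both are constant.
Concatenate an element of $\cA'$ with a second element of $\cA'$ in which the
signs of the last $d-1$ coordinates have been changed. The resulting set
$\Lambda_1(h)$ has weight $W(\cA')^2$, so it is heavy. Its elements are bridges
that end at $2he_1$ and have a common length, which lies between $2$ and $2n$.

\pt{3} Let $2\le j\le d$. Exchanging the coordinates $1$ and $j$ in
$\Lambda_1(h)$ gives a heavy set of walks with a common length at most $2n$ and
offset $2he_j^\perp$. These walks need not be bridges. However, \eqref{fdef}
shows that the bridges of length at most $4n$ with this offset have weight at
least $e^{-F(2n)}W(\Lambda_1(h))$. Their length and height take at most
$(4n)^2$ values. So there is a heavy set $\Lambda_j(h)$ of bridges with a
common length at most $4n$, a common height $q_j(h)$, and offset $2he_j^\perp$.

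\pt{4} For $(h_1,\dots,h_d)\in\{1,\dots,K\rho\}^d$, concatenate one element of
each of $\Lambda_1(h_1),\dots,\Lambda_d(h_d)$. The length is constant on each
of these sets, so the weights multiply. We get a heavy set of bridges of length
at most $4dn$, all ending at
\begin{equation}
x=\Bigl(2h_1+\sum_{j=2}^dq_j(h_j),\,2h_2,\,\dots,\,2h_d\Bigr).
\end{equation}
Call this set $\Gamma(x)$. The point $x$ determines $h_2,\dots,h_d$, and then
also $h_1$. Hence the set $E$ of these points has $(K\rho)^d$ elements. \qed

\subsection{Proof of Lemma \ref{lem-loop}}

It is enough to show that
\begin{equation}\label{onestep}
|\cB_m^j(y)|\le(m+2)^4\,|\cB_{m+2}^{j-1}(y)|,\qquad m\ge0,\ j\ge1,
\end{equation}
and to apply this $J$ times. We construct a map from $\cB_m^j(y)$ to
$\cB_{m+2}^{j-1}(y)$. If $R(\pi)=0$, we simply append two steps $e_1$ to $\pi$.
From now on suppose that $R(\pi)\ge1$.

\pt{1} Let $t$ be the first repeat time of $\pi$, and let $s<t$ be the time
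with $\pi_s=\pi_t$. Delete the $q=t-s\ge2$ steps between $s$ and $t$, and call
the remaining path $\pi'$. It has the same endpoint as $\pi$, and it still
satisfies \eqref{bridge}. Each repeat time of $\pi'$ corresponds to a repeat
time of $\pi$ later than $t$. Hence $R(\pi')\le R(\pi)-1$.

\pt{2} The deleted steps form a loop through $q$ distinct points. Permute them
cyclically, by an amount $r\in\{0,\dots,q-1\}$, so that the loop starts at one
of its lowest points. This gives a path $\lambda$ with $\lambda_q=0$ and with
non-negative heights. Its maximal height is attained at some time
$w\in\{1,\dots,q-1\}$. Let $\lambda^-$ consist of the first $w$ steps of
$\lambda$. Let $\lambda^+$ consist of the other $q-w$ steps, with the sign of
the first coordinate changed.

Both $\lambda^-$ and $\lambda^+$ are walks that start at their minimal height
and end at their maximal height. Therefore
$\beta=(e_1)\circ\lambda^-\circ(e_1)\circ\lambda^+$, where $(e_1)$ denotes a
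single step, is a bridge. It has length $q+2$ and offset $0$. By \eqref{Radd},
$\pi'\circ\beta\in\cB_{m+2}^{j-1}(y)$. We take this path as the image of $\pi$.

\pt{3} The path $\pi$ is determined by its image and by
$(s,q,r,w)\in\{0,\dots,m\}^4$. Including the case $R(\pi)=0$, each path has at
most $(m+1)^4+1\le(m+2)^4$ preimages. This proves \eqref{onestep}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Remaining proofs}\label{sec-rest}

\subsection{Proof of Corollary \ref{cor-poly}}

Write $n=2m+2$ with $m\ge1$. For $m\ge2$, insert Theorem~\ref{thm-main}(ii)
into Theorem~\ref{thm-poly}, and absorb the factor $\kappa\mu^{-2}m^{-d-3}$ into
the exponential. The case $m=1$ follows from $p_4\ge1$. \qed

\subsection{Proof of Corollary \ref{cor-approx}}

Consider a path of length $kT$ in which any $T+1$ consecutive points are
distinct. It splits into $k$ walks of length $T$. Hence
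$\mu_T^{\rm mem}\le c_T^{1/T}$.

For the tube, choose $y$ with $|\cB_T(y)|\ge b_T/(2T+1)^{d-1}$. Concatenate
bridges taken alternately from $\cB_T(y)$ and $\cB_T(-y)$, two sets of equal
size. Each of these bridges has one of its ends on the first coordinate axis,
so the resulting walk stays in $\Z\times\{-T,\dots,T\}^{d-1}$. Hence
$\mu_T^{\rm tube}\ge|\cB_T(y)|^{1/T}$. Theorem~\ref{thm-main} now gives
\begin{equation}
\log\mu_T^{\rm mem}-\log\mu_T^{\rm tube}\le CT^{-1+1/d}\log^2T.
\end{equation}
The claim follows because $\mu_T^{\rm mem}\le2d$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Discussion}\label{sec-disc}

The proof uses little about the model: the inequalities \eqref{basic}, the
symmetries of the lattice, and the fact that a walk of length $m$ occupies
$m+1$ sites. No information about the typical size of the walk is needed. This
sets it apart from the approach in \cite{Hu}, which feeds bounds on the
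displacement into the Hammersley--Welsh argument.

The following heuristic indicates what is gained. Suppose that a bridge of
height $h$ typically has length $h^{1/\nu}$. A half-space walk of length $N$
then has room for about $N^{\nu/(1+\nu)}$ bridges of distinct heights, and this
is the loss that one expects from unfolding alone. With the predicted value
$\nu\approx0.588$ for $d=3$, the exponent is about $0.37$. The unconditional
exponent $\frac13$ of Theorem~\ref{thm-main} is smaller.

Two questions are left open. First, our bound is still far from the conjectured
polynomial bound on $c_n/\mu^n$. The exponent $\frac1d$ is dictated by the
factor $N/K^d$ in \eqref{levelk}. It corresponds to a walk that fills a cube of
side $N^{1/d}$ in concentric layers around its endpoint, so that every exit
crosses of the order of $N^{1/d}$ layers. Lowering the exponent by the present
method would require a proof that such walks are rare. For the same reason, the
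method gives nothing beyond \cite{HW} when $d=2$. Second, we do not know whether
the factor $\log^2n$ can be removed. One logarithm counts the scales, and the
other is the price of recording a cut or removing a loop.

\end{document}
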